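\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Diff}{\mathrm{Diff}_G}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}

\newtheorem{teo}{Theorem}
\newtheorem{lema}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
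\newtheorem{conjec}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{obs}{Remark}
\numberwithin{equation}{section}

\title{Arnold's transversality conjecture for regions\\ with an arbitrary compact symmetry group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the generic multiplicities of the Dirichlet and Neumann eigenvalues in regions of $\R^n$ invariant under any compact group $G\subset O(n)$ that is not transitive on the sphere. The operators that commute with the Laplacian and with the invariant functions form an algebra $\cM$, which contains $G$ and does not change when the region is deformed. We prove that Arnold's transversality conjecture holds relative to $\cM$ outside a set of regions of infinite codimension. In particular, every eigenspace of a generic region is an irreducible $\cM$-module. This gives a necessary and sufficient condition for generic irreducibility under $G$. It also proves the conjecture in its original form whenever the singular orbits have codimension at least two in $\R^n/G$. For $U(3)$ acting on $\C^3\oplus\C^3$, we show that $\cM$ forces multiplicities that no group with the same orbits explains.
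\end{abstract}

\tableofcontents

\section{Introduction}

The eigenvalues of the Laplacian in a generic bounded region are simple. Results of this kind go back to Micheletti \cite{Mi} and Uhlenbeck \cite{Uh}, and Henry's calculus of boundary perturbations \cite{He} has become a standard way of proving them.

Symmetry changes the picture. If a region $\Omega\subset\R^n$ is invariant under a compact group $G\subset O(n)$, then $G$ acts by $\Gamma_gu=u\circ g^{-1}$ on each eigenspace of the problem
\begin{equation}\label{eig}
(\Delta+\lambda)u=0\ \text{ in }\Omega,\qquad
u=0\ \text{ or }\ \frac{\partial u}{\partial N}=0\ \text{ on }\partial\Omega .
\end{equation}
An eigenvalue is \emph{$G$-simple} when this real representation is irreducible. Arnold \cite{Ar} proposed that symmetric membranes behave like invariant quadratic forms in finite dimension. His proposal has a weak form and a strong form.

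\begin{conjec}\label{c1}
In a generic $G$-invariant region, every eigenvalue is $G$-simple.
\end{conjec}

\begin{conjec}\label{c2}
Consider a generic family of $G$-invariant regions with any finite number of parameters. For each of its members and each positive eigenvalue, every $G$-invariant quadratic form on the eigenspace is the first variation of the Dirichlet integral under some symmetric perturbation of the region.
\end{conjec}

Driscoll \cite{Dr} obtained a partial answer for $\Z_3$. Pereira \cite{Pe} studied the Dirichlet problem systematically and proved Conjecture \ref{c1} for finite groups whose irreducible representations have dimension at most two. Marrocos and Pereira \cite{MP} proved it for the same groups in the Neumann case. They stated the conjecture for all compact groups and postponed the study of infinite groups.

More is known when one may vary a Riemannian metric on a closed manifold. After the work of Zelditch \cite{Ze}, Morozov and Shelukhin \cite{MS} proved generic irreducibility for all finite groups. Free torus actions are treated in \cite{CJLS}, and principal bundles in \cite{BM}. Irreducibility fails on irreducible compact symmetric spaces of higher rank \cite{PR}, and de Oliveira and Marrocos \cite{OM} have looked for hidden symmetries behind this failure. In the absence of symmetry, transversality fails for some metrics \cite{CdV}, but Greilhuber and Kepplinger \cite{GK} showed that these form a set of infinite codimension.

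In problem (\ref{eig}) only the boundary moves. When $\dim G>0$, the geometry of the orbits cannot be perturbed, and it may force multiplicities that $G$ does not. For instance, $SU(2)$ and $O(4)$ have the same invariant regions in $\C^2\times\R$. One must therefore find all the forced multiplicities, and then show that there are no others.

We do this for every compact group, apart from those whose only invariant regions are balls and spherical shells. Let $\cM$ be the algebra of bounded operators on $L^2(\Omega)$ that commute with the differential expression $\Delta$ and with multiplication by invariant functions. It is the same for both boundary conditions, and it does not change when $\Omega$ is deformed (Proposition \ref{pM}). Our results hold for both boundary conditions and require no free orbit.

\begin{description}
\item{(I)} Conjectures \ref{c1} and \ref{c2} are true once $G$ is replaced by $\cM$ (Theorem \ref{main} and Corollary \ref{gen}). This is the main result.

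\item{(II)} Conjecture \ref{c1} itself holds in a deformation class of regions if and only if the irreducible $\cM$-submodules of $L^2(\Omega)$ are irreducible under $G$. Otherwise it fails for every region in the class (Corollary \ref{crit}).

\item{(III)} Both conjectures hold as stated if the singular orbits have codimension at least two in $\R^n/G$ (Theorem \ref{classical}). This covers all but finitely many representations of each compact connected simple Lie group, up to trivial summands. It also covers every torus not containing the rotation group of a single plane, and every finite group (Corollary \ref{examples}).

\item{(IV)} In general, $\cM$ cannot be replaced by the largest group with the same orbits as $G$, even if $G$ has a free orbit (Theorem \ref{u3}).
\end{description}

The proof starts as in \cite{MP}. A failure of transversality is a quadratic relation among boundary values of eigenfunctions. If the relation persists under perturbation, it can be differentiated along rapidly oscillating perturbations, a method due to Henry \cite{He}. Marrocos and Pereira do this once and keep the leading term. We iterate the process and keep all terms, on a piece of the boundary that has first been made spherical. Each step produces only symmetrized products of operators, and the main difficulty is to recover ordered products. We separate the two orders by using relations of very high degree and then interpolating polynomially in the degree.

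Section \ref{s2} collects preliminaries and Section \ref{s3} studies $\cM$. The results above are proved in Section \ref{s4}, using a boundary calculation that is deferred to Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Definitions and notation}

Throughout, $n\geq2$ and $G\subset O(n)$ is a compact group that is not transitive on $S^{n-1}$. A \emph{region} is a bounded, connected, $G$-invariant open set. We fix a region $\Omega$ with $C^\infty$ boundary and one of the two boundary conditions. Functions are real unless stated otherwise. We write $(\cdot,\cdot)$ for the $L^2$ product and
\[
\langle f\rangle(x)=\int_Gf(gx)\,dg
\]
for the average over $G$. Let $\cA$ be the algebra of differential operators generated by $\Delta$ and the invariant polynomials. Its action on invariant polynomials underlies the Laplacian algebras of Mendes and Radeschi \cite{MR}. We shall often use the identity
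\begin{equation}\label{grad}
2\nabla f\cdot\nabla=[\Delta,f]-(\Delta f).
\end{equation}

Let $\cB^m$ be the space of equivariant $C^m$ maps $\overline\Omega\to\R^n$, and let $\Diff^m(\Omega)$ be the open subset of embeddings. The perturbed regions are the sets $h(\Omega)$ with $h\in\Diff^m(\Omega)$. Our results are for $2\leq m\leq\infty$, but the proofs also use $m=1$.

\subsection{Perturbation of the region}\label{spert}

Let $H$ be $H^1_0(\Omega)$ or $H^1(\Omega)$, according to the boundary condition. Pulling back the Dirichlet integral and the $L^2$ product of $h(\Omega)$ gives bilinear forms $\mathfrak a_h$ and $\mathfrak b_h$ on $H$. They involve only the first derivatives of $h$, and they are real analytic in $h\in\Diff^1(\Omega)$.

Let $\lambda_0$ be an eigenvalue of $h_0(\Omega)$, with eigenspace $E$. For $h$ near $h_0$ in $\cB^1$, let $E_h$ be the sum of the eigenspaces of $h(\Omega)$ with eigenvalues near $\lambda_0$. The corresponding Riesz projection $\Pi_h$ on $H$ is analytic in $h$ \cite{Ka}, and
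\[
v\longmapsto u(h,v)=\bigl(\Pi_h(v\circ h_0)\bigr)\circ h^{-1}
\]
is an isomorphism from $E$ to $E_h$.

The \emph{first variation} of an eigenvalue $\lambda$ of $h(\Omega)$ in the direction $\dot h\in\cB^1$ is the form on its eigenspace given by
\[
\mathring M_h(\dot h)(u,v)=\bigl(\partial_h\mathfrak a_h[\dot h]-\lambda\,\partial_h\mathfrak b_h[\dot h]\bigr)(u\circ h,v\circ h).
\]
We identify symmetric forms on an eigenspace with symmetric operators.

Suppose that $h$ and $\dot h=V\circ h$ are smooth, and put $\sigma=V\cdot N$. On the boundary of $h(\Omega)$, define the \emph{trace} $\phi$ of an eigenfunction $u$ and an operator $S(\sigma)$ by
\[
\begin{array}{lll}
\phi=\partial u/\partial N,\quad&S(\sigma)\phi=\sigma\phi&\text{(Dirichlet)},\\[2pt]
\phi=u,&S(\sigma)\phi=-\dv(\sigma\nabla\phi)-\lambda\sigma\phi\quad&\text{(Neumann)}.
\end{array}
\]
Here $\dv$ and $\nabla$ are tangential. We use two classical formulas (see \cite{He} and \cite[Section 3]{MP}). The first is Hadamard's formula
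\begin{equation}\label{had}
\mathring M_h(\dot h)(u,u)=\mp\int_{\partial h(\Omega)}\phi\,S(\sigma)\phi ,
\end{equation}
with the minus sign in the Dirichlet case. The second concerns a smooth curve of eigenfunctions along which $\dot\lambda=0$ at the given point. Its derivative at fixed $x$ satisfies
\begin{equation}\label{shape}
(\Delta+\lambda)\dot u=0,\qquad
\dot u=-S(\sigma)\phi\ \ \text{(Dirichlet)},\qquad
\frac{\partial\dot u}{\partial N}=-S(\sigma)\phi\ \ \text{(Neumann)},
\end{equation}
where the last two equations hold on the boundary.

\subsection{Sets of infinite codimension}

The following notion is essentially that of \cite{GK}.

\begin{defi}
A subset of $\Diff^m(\Omega)$ has \emph{infinite codimension} if, for every $p\geq0$, the $C^1$ families $[0,1]^p\to\Diff^m(\Omega)$ that avoid it form a residual set.
\end{defi}

Such sets are meagre, and they are stable under countable unions.

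\begin{lema}\label{codim}
Let $\cY$ be the common zero set of a family of real analytic functions on an open subset of $\cB^1\times\R^d$. Suppose that $\cY$ contains no nonempty analytic submanifold of finite codimension. Then its projection to $\cB^1$ meets $\Diff^m(\Omega)$ in a set of infinite codimension.
\end{lema}

\begin{proof}
We show by induction on $k$ that $\cY$ is covered by countably many analytic submanifolds of codimension $k$. This is clear for $k=0$. Let $\cZ$ be a member of such a cover, which we may identify with a ball in a separable Banach space. Some function $\varphi$ of the family is not identically zero on $\cZ$, so it vanishes to finite order at each point of $\cY\cap\cZ$. At such a point, some iterated derivative of $\varphi$ along vectors from a fixed countable dense set vanishes and has nonzero differential. Hence $\cY\cap\cZ$ lies in countably many hypersurfaces of $\cZ$.

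Take $k>p+d$. Smooth maps are dense in $\cB^1$, so we can cover $\cY$ by countably many sets $\{F=0\}\cap(B_1\times B_2)$ of the following kind. The sets $B_1\subset\cB^1$ and $B_2\subset\R^d$ are closed balls, and $F$ takes values in $\R^k$. Near $B_1\times B_2$, the differential $dF$ is surjective on $T\times\R^d$, for some finite dimensional space $T$ of smooth maps.

The families $\gamma$ that meet the projection of such a set form a closed set, by compactness of $[0,1]^p\times B_2$. For a given $\gamma$, the solutions $(v,s,y)$ of $F(\gamma(s)+v,y)=0$ with $v\in T$ form a $C^1$ manifold of dimension $\dim T+p+d-k<\dim T$. So $\gamma+v$ avoids the projection for almost every small $v$, and the closed set is nowhere dense.
\end{proof}

\section{The symmetry algebra of a region}\label{s3}

\subsection{Definition and stability}

\begin{defi}
A \emph{symmetry} of an invariant open set $\Omega'$ is a bounded operator $T$ on $L^2(\Omega')$ that commutes with multiplication by bounded invariant functions and satisfies
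\[
(T\varphi,\Delta\psi)=(T\Delta\varphi,\psi)\qquad\text{for all }\varphi,\psi\in C^\infty_c(\Omega').
\]
The set of symmetries is denoted by $\cM(\Omega')$.
\end{defi}

A symmetry preserves the functions supported in a given invariant set. If $\varphi$ is a test function, then $\Delta^jT\varphi=T\Delta^j\varphi\in L^2$ for all $j$, so $T\varphi$ is a test function too. Thus $\cM(\Omega')$ is a weakly closed algebra, stable under adjoints, that contains $\Gamma(G)$. Its elements restrict to invariant open subsets. By means of invariant cutoffs they also act on $C^\infty(\Omega')$, where they commute with $\Delta$ and with smooth invariant functions.

\begin{prop}\label{pM}
Let $h_0\in\Diff^2(\Omega)$.
\begin{enumerate}
\item The symmetries of $h_0(\Omega)$ commute with its Dirichlet and Neumann Laplacians.
\item There is a region $\Omega_-\Subset h_0(\Omega)$ such that the restriction $\cM(h(\Omega))\to\cM(\Omega_-)$ is an isomorphism for all $h$ near $h_0$.
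\end{enumerate}
\end{prop}

\begin{proof}
1. Let $T$ be a symmetry and let $f\geq0$ be an invariant test function. By (\ref{grad}), $T$ commutes with $\dv f\nabla$. So, for smooth $u$ and $v$,
\begin{equation}\label{form}
\int f\,\nabla Tu\cdot\nabla v=\int f\,\nabla u\cdot\nabla T^*v .
\end{equation}
The operator $R=(\|T\|^2-T^*T)^{1/2}$ is also a symmetry, and therefore
\[
\int f|\nabla Tu|^2+\int f|\nabla Ru|^2=\|T\|^2\int f|\nabla u|^2 .
\]
Let $f$ increase to $1$. We find that $T$ and $T^*$ are bounded on $H^1$, and that (\ref{form}) holds on $H^1$ with $f=1$. They preserve $H^1_0$ because they preserve test functions. This proves the assertion.

2. Choose a smooth invariant hypersurface $Y$ that is $C^2$ close to $\partial h_0(\Omega)$. Use normal coordinates $(y,d)\in Y\times(-\delta,\delta)$, where $d$ is the signed distance to $Y$, and let $\Omega_-=\{d<-\delta/2\}$. We may arrange that, for $h$ near $h_0$, the boundary of $h(\Omega)$ is a graph $d=\varrho(y)$ with $|\varrho|<\delta/2$. In the collar,
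\[
\Delta=\partial_d^2+(\Delta d)\,\partial_d+\Delta_d ,
\]
where $\Delta_d$ is the Laplacian of the parallel hypersurface. Its coefficients are rational in $d$.

Let $T\in\cM(\Omega_-)$. On $\{-\delta<d<-\delta/2\}$ it commutes with $\partial_d$ and with functions of $d$. So it has the form $T_0\otimes1$ there, with $T_0$ bounded on $L^2(Y)$ and preserving $C^\infty(Y)$. The operator $T_0$ commutes with the invariant functions on $Y$, and with $\Delta_d$ for $-\delta<d<-\delta/2$. By analyticity in $d$, it commutes with $\Delta_d$ for all $|d|<\delta$. Hence $T_0\otimes1$ extends $T$ to a symmetry of $h(\Omega)$.

Any other extension also commutes with $\partial_d$. It therefore agrees with $T_0\otimes1$ on functions independent of $d$, and on their products with invariant cutoffs. These products span a dense subspace over the collar, so the extension is unique.
\end{proof}

From now on we identify these algebras and write $\cM$. Every eigenspace $E$ is an $\cM$-module. We denote by $\Sym_\cM(E)\subset\Sym_G(E)$ the spaces of symmetric operators on $E$ that commute with $\cM$ and with $G$, respectively.

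\subsection{Consequences for the eigenvalues}

\begin{prop}\label{model}
In the notation of Section \ref{spert}, with $h_0\in\Diff^m(\Omega)$, there are isometric isomorphisms of $\cM$-modules $U_h:E_h\to E$ such that
\[
X(h)=U_h(-\Delta)U_h^{-1}\in\Sym_\cM(E)
\]
is smooth in $h$ near $h_0$. Moreover $X(h_0)=\lambda_0$ and $dX(h_0)=\mathring M_{h_0}$.
\end{prop}

\begin{proof}
Take a nonzero invariant test function $f\geq0$ on $\Omega_-$. For $u\in E_h$, let $j_hu$ be the orthogonal projection of $fu$ on $E$. The map $j_h$ commutes with $\cM$, and $j_hu(h,v)$ is smooth in $h$. By unique continuation, $j_{h_0}$ is positive definite. Put $U_h=j_h(j_h^*j_h)^{-1/2}$, so that $U_{h_0}=1$.

With $e_hv=(U_h^{-1}v)\circ h$, the form $X(h)-\lambda_0$ equals $(\mathfrak a_h-\lambda_0\mathfrak b_h)(e_h\cdot,e_h\cdot)$. The range of $e_{h_0}$ lies in the kernel of $\mathfrak a_{h_0}-\lambda_0\mathfrak b_{h_0}$, so the derivative at $h_0$ is $\mathring M_{h_0}$.
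\end{proof}

Thus the first variation always lies in $\Sym_\cM(E)$, and the next property is the strongest that can hold.

\begin{defi}
An eigenvalue of $h(\Omega)$ with eigenspace $E$ is \emph{transversal} if $\mathring M_h$ maps onto $\Sym_\cM(E)$.
\end{defi}

The following lemma constructs symmetries out of quadratic relations. Its idea is that of the uniqueness of the Gelfand--Naimark--Segal representation.

\begin{lema}\label{gns}
Let $u_1,\dots,u_r\in L^2(\Omega')$ solve $(\Delta+\lambda)u=0$ in a region $\Omega'$, and let $\epsilon_\alpha=\pm1$. Suppose that
\begin{equation}\label{R}
\sum_\alpha\epsilon_\alpha\langle Au_\alpha\cdot Bu_\alpha\rangle=0\ \text{ in }\Omega'\qquad\text{for all }A,B\in\cA .
\end{equation}
Then $\sum_\alpha\epsilon_\alpha(Xu_\alpha,u_\alpha)=0$ for every bounded operator $X$ that commutes with $\cM(\Omega')$.
\end{lema}

\begin{proof}
Put $\mathbf u=(u_1,\dots,u_r)$. Let $\cH\subset L^2(\Omega')^r$ be the closed span of the vectors $fA\mathbf u$, where $A\in\cA$ and $f$ is continuous, invariant and compactly supported. Let $P$ be the orthogonal projection on $\cH$. It commutes with invariant functions. We claim that its matrix entries are symmetries.

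Let $C_s=\cos(s\sqrt{-\Delta})$ be the wave propagator of $\R^n$, and let $\chi\in\cH^\perp$ have compact support. All the functions $A\mathbf u$ extend holomorphically to one complex neighbourhood of this support. So there is $s_0>0$, independent of $A$, such that $\sum_js^{2j}\Delta^jA\mathbf u/(2j)!$ converges near the support for $|s|<s_0$. The sum solves the wave equation with data $(A\mathbf u,0)$. After decreasing $s_0$, finite propagation speed gives
\[
(C_s\chi,A\mathbf u)=\sum_j\frac{s^{2j}}{(2j)!}\,(\chi,\Delta^jA\mathbf u)=0 .
\]
Continuous invariant functions are uniform limits of invariant polynomials on compact sets. Hence $C_s\chi\in\cH^\perp$ for $|s|<s_0$.

For vector valued test functions $\varphi,\psi$ and small $s$, it follows that
\[
(P\varphi,C_s\psi)=(P\varphi,C_sP\psi)=(C_s\varphi,P\psi).
\]
Differentiating twice at $s=0$ proves the claim.

Let $\epsilon=\mathrm{diag}(\epsilon_\alpha)$. We have $P\mathbf u=\mathbf u$, and (\ref{R}) gives $P\epsilon P=0$. Acting componentwise, $X$ commutes with $P$. Therefore $(\epsilon X\mathbf u,\mathbf u)=(P\epsilon PX\mathbf u,\mathbf u)=0$.
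\end{proof}

\section{Transversality and generic irreducibility}\label{s4}

\subsection{Arbitrary compact groups}

\begin{teo}\label{main}
Let $G\subset O(n)$ be a compact group that is not transitive on $S^{n-1}$, let $\Omega$ be a smooth region, and let $2\leq m\leq\infty$. Then, for all $h\in\Diff^m(\Omega)$ outside a set of infinite codimension, every positive Dirichlet or Neumann eigenvalue of $h(\Omega)$ is transversal.
\end{teo}

\begin{proof}
\emph{Step 1: reduction to an analytic set.} Suppose that an eigenvalue $\lambda>0$ of $h(\Omega)$ is not transversal. Then some nonzero $\Phi\in\Sym_\cM(E)$ is orthogonal to the range of $\mathring M_h$ for the trace product. Write $\Phi=\sum_{\alpha=1}^r\epsilon_\alpha u_\alpha\otimes u_\alpha$ with $\epsilon_\alpha=\pm1$. Then
\begin{equation}\label{Y}
(\mathfrak a_h-\lambda\mathfrak b_h)(u_\alpha\circ h,\psi)=0,\qquad
\sum_\alpha\epsilon_\alpha\mathring M_h(\dot h)(u_\alpha,u_\alpha)=0
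\end{equation}
for all $\psi\in H$ and $\dot h\in\cB^1$. Since $\sum\epsilon_\alpha(\Phi u_\alpha,u_\alpha)=\operatorname{tr}\Phi^2>0$, Lemma \ref{gns} shows that (\ref{R}) fails.

Fix $r$ and the signs. Consider all tuples $(h,\lambda,u_1\circ h,\dots,u_r\circ h)$ in the separable space $\Diff^1(\Omega)\times(0,\infty)\times H^r$ for which (\ref{Y}) holds and (\ref{R}) fails. By interior regularity, the failure of (\ref{R}) is an open condition on solutions of (\ref{Y}).

Near any one of these tuples, with eigenspace $E$, we can write $u_\alpha=u(h,v_\alpha)$ and use the coordinates
\[
z=(h,\lambda,v_1,\dots,v_r)\in\cB^1\times\R\times E^r .
\]
In these coordinates the tuples form a set $\cY$, defined in an open set by the analytic equations (\ref{Y}). Countably many such sets cover all tuples.

By Lemma \ref{codim}, it is enough to show that $\cY$ contains no submanifold of finite codimension. Suppose that it contains $\cZ=F^{-1}(0)\neq\emptyset$, where $F$ is an analytic submersion from an open set to $\R^k$. We call a point or a direction \emph{smooth} if its first component is $C^\infty$.

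\emph{Step 2: a spherical piece of boundary.} Fix a smooth function $\psi$ with $\psi(s)=0$ for $s\leq-2$ and $\psi(s)=s$ for $s\geq-1$. Fix also an equivariant operator $\mathcal E$ that extends maps from $\partial\Omega$ to $\overline\Omega$, by making them constant along normals and cutting off. For a smooth embedding $h$, put $R=\max_{\partial\Omega}|h|$ and
\[
h^\eta=h-\mathcal E\Bigl(\eta\,\psi\Bigl(\frac{|h|-R}{\eta}\Bigr)\frac h{|h|}\Bigr).
\]
Where $|h|\geq R-2\eta$ on $\partial\Omega$, the tangential gradient of $|h|$ is $O(\sqrt\eta)$. So $h^\eta\to h$ in $\cB^1$ as $\eta\to0$, uniformly on compact families of smooth embeddings.

Where $|h|>R-\eta$ on $\partial\Omega$, we have $|h^\eta|=R$. Thus $h^\eta(\Omega)$ coincides, near one of its boundary orbits, with a ball centred at the origin. Write $z^\eta$ for the point obtained from $z$ by replacing $h$ with $h^\eta$.

Take $z_0\in\cZ$ and a linear map $e$ from $\R^k$ to the smooth directions with $dF(z_0)e=1$. For small $\delta$ we have $|F(z_0+ec)-c|<\delta/2$ on the ball $|c|\leq\delta$. Choose a smooth point $z_1$ close to $z_0$, and then a small $\eta$. The continuous map
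\[
c\longmapsto c-F\bigl((z_1+ec)^\eta\bigr)
\]
sends this ball to itself, so it has a fixed point by Brouwer's theorem.

Hence $\cZ$ contains a smooth point whose region coincides, near a boundary orbit, with a ball centred at the origin. By Theorem \ref{boundary} below, (\ref{R}) holds at this point. This contradicts the definition of $\cY$.
\end{proof}

Decompose an eigenspace as $E=\bigoplus E_i^{m_i}$, where the $E_i$ are inequivalent irreducible $\cM$-modules. Let $\kappa_i\in\{1,2,4\}$ be the dimension of $\operatorname{End}_\cM(E_i)$, and put
\[
c(E)=\dim\Sym_\cM(E)-1=\sum_i\Bigl(m_i+\kappa_i\frac{m_i(m_i-1)}2\Bigr)-1 .
\]

\begin{coro}\label{gen}
Under the hypotheses of Theorem \ref{main}, the following hold.
\begin{enumerate}
\item Near a transversal eigenvalue with eigenspace $E$, the embeddings for which it does not split form a submanifold of codimension $c(E)$.
\item In a residual set of $p$-parameter families, all eigenspaces of all members satisfy $c(E)\leq p$.
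\item For a residual set of $h\in\Diff^m(\Omega)$, every Dirichlet or Neumann eigenspace of $h(\Omega)$ is an irreducible $\cM$-module.
\end{enumerate}
\end{coro}

\begin{proof}
The set in 1 is the preimage of the scalars under the submersion $X$ of Proposition \ref{model}. So the embeddings that have a transversal eigenvalue with $c(E)>p$ lie in countably many submanifolds of codimension greater than $p$. A generic family avoids these, as in the proof of Lemma \ref{codim}. It also avoids the exceptional set of Theorem \ref{main}. Since the Neumann eigenvalue $0$ is simple, 2 follows.

Take $p=0$ to obtain 3. Indeed, the orthogonal projection on a submodule of $E$ belongs to $\Sym_\cM(E)$, so $c(E)=0$ implies that $E$ is irreducible.
\end{proof}

\begin{coro}\label{crit}
Let $\mathcal U$ be the component of the inclusion in $\Diff^m(\Omega)$. The following are equivalent.
\begin{enumerate}
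\item Every irreducible $\cM$-submodule of $L^2(\Omega)$ is irreducible under $G$.
\item For a residual set of $h\in\mathcal U$, all Dirichlet and Neumann eigenvalues of $h(\Omega)$ are $G$-simple.
\item For some $h\in\mathcal U$ and one of the two boundary conditions, all eigenvalues of $h(\Omega)$ are $G$-simple.
\end{enumerate}
\end{coro}

\begin{proof}
An irreducible submodule of $L^2(h(\Omega))$ projects injectively into some eigenspace. By unique continuation, that eigenspace restricts injectively to $L^2(\Omega_-)$, which is itself a submodule of $L^2(h(\Omega))$. So these two spaces have the same irreducible submodules up to isomorphism.

By Proposition \ref{pM}, condition 1 for $h(\Omega)$ is therefore independent of $h\in\mathcal U$. The first sentence of the proof now shows that 3 implies 1. Corollary \ref{gen} shows that 1 implies 2, and 2 implies 3 by Baire's theorem.
\end{proof}

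\subsection{Groups for which the original conjectures hold}

An orbit is \emph{singular} if its dimension is not maximal. The singular orbits form a finite union of orbit type strata in $\R^n/G$. The codimension of this union depends only on the identity component $G^0$. We denote the Lie algebra of $G$ by $\mathfrak g$.

\begin{teo}\label{classical}
Suppose that the singular orbits have codimension at least two in $\R^n/G$. Then $\Sym_\cM(E)=\Sym_G(E)$ for every eigenspace $E$ of every region $h(\Omega)$. Consequently, Theorem \ref{main} and Corollary \ref{gen} hold with $G$ in place of $\cM$, and Conjectures \ref{c1} and \ref{c2} are true for $G$.
\end{teo}

\begin{proof}
We first show that the vector fields in $\cA$ span $\R^n$ at almost every point. The argument is a Euclidean version of Wilking's argument for dual foliations \cite{Wi}.

The normal spaces $\mathfrak n_x=(\mathfrak gx)^\perp$ form an analytic distribution on the open set $O$ of nonsingular orbits. A line normal to one orbit is normal to all the orbits it meets, because $\xi(x+sv)\cdot v=\xi x\cdot v$ for $\xi\in\mathfrak g$.

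The pairs $(x,v)$ with $x$ on a principal orbit and $v\in\mathfrak n_x$ form a manifold of dimension $n+\dim(\R^n/G)$. Those for which the line $x+\R v$ meets a given singular stratum $Y$ are images of triples $(y,v,s)$, with $y\in Y$, $v\in\mathfrak n_y$ and $s\in\R$. The space of such triples has dimension $n+\dim(Y/G)+1$, which is smaller. So almost every normal line lies in $O$.

The shape operator $\mathsf A_v$ of the orbit $Gx$ is invertible for $v$ near $x$. We can therefore choose $(x,v)$ so that $x+\R v\subset O$ and $\mathsf A_v$ is invertible. Let $\mathsf A_ve=\kappa e$ with $e\neq0$, and put $y=x+v/\kappa$. By Weingarten's formula,
\[
\xi y\cdot e=\xi x\cdot e-\kappa^{-1}\mathsf A_v(\xi x)\cdot e=0\qquad(\xi\in\mathfrak g).
\]
Thus $e$ and $x-y$ both lie in $\mathfrak n_y$. For small $s$, the segment from $y$ to $x+se$ lies in $O$ and is tangent to $\mathfrak n$.

By the theorem of Nagano and Sussmann \cite{Na,Su}, the points accessible from $x$ along an analytic distribution form a leaf whose tangent space is spanned by the iterated brackets of its sections. Here this tangent space contains $\mathfrak n_x$ and all eigenvectors of $\mathsf A_v$, so it is $\R^n$.

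Near a principal orbit, $\mathfrak n$ is spanned by gradients of invariant polynomials. These fields and their brackets belong to $\cA$ by (\ref{grad}). They are polynomial and span $\R^n$ at $x$, so they span it almost everywhere.

Now let $\Phi=\sum\epsilon_\alpha u_\alpha\otimes u_\alpha\in\Sym_G(E)$ be orthogonal to $\Sym_\cM(E)$. For $A,B\in\cA$ and an invariant test function $f$, the quadratic form $u\mapsto\int f\,Au\,Bu$ belongs to $\Sym_\cM(E)$. Hence (\ref{R}) holds.

The analytic kernel $\Phi(x,y)=\sum\epsilon_\alpha u_\alpha(x)u_\alpha(y)$ is invariant under the diagonal action of $G$. So (\ref{R}) says that $A_xB_y\Phi$ vanishes on the diagonal. At a point $x$ of the region where the fields in $\cA$ span $\R^n$, all derivatives of $\Phi$ at $(x,x)$ then vanish. Therefore $\Phi=0$.
\end{proof}

\begin{coro}\label{examples}
Conjectures \ref{c1} and \ref{c2} hold, for both boundary conditions, in each of the following cases.
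\begin{enumerate}
\item Every nonzero element of $\mathfrak g$ has rank at least $\dim G+2$. This condition is vacuous for finite groups.
\item The algebra $\mathfrak g$ is simple, and the fixed space of $G^0$ has codimension greater than $\dim G\,(\dim G+1)$.
\item The group $G^0$ is a torus, and $\mathfrak g$ has no element of rank two.
\item The group $G^0$ is $SO(d)$ acting diagonally on $(\R^d)^k$, with $k\geq d\geq2$. This includes the group $O(d)\times S_k$ of $k$ identical particles.
\end{enumerate}
\end{coro}

\begin{proof}
We check the hypothesis of Theorem \ref{classical}, and may assume that $G$ is connected. Let $y$ lie on a singular orbit, with isotropy group $G_y$. By the slice theorem, its stratum in $\R^n/G$ has the dimension of the fixed space of $G_y$ in $\mathfrak n_y$. Take $\xi\neq0$ in the Lie algebra of $G_y$. The stratum has dimension at most $n-\rank\xi$, while $\dim(\R^n/G)\geq n-\dim G$. This proves 1.

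In case 2, $\mathfrak g$ has a basis of conjugates of any nonzero $\xi$. So the fixed space of $G$ has codimension at most $\dim G\cdot\rank\xi$, and 1 applies.

In case 3, $G_y$ acts trivially on $\mathfrak gy$. If the stratum had codimension one, $G_y$ would be transitive on the unit sphere of the complement of its fixed space in $\mathfrak n_y$. Since $G_y$ is abelian, this sphere would be a circle, and $\xi$ would have rank two.

In case 4, the orbit space consists of the $k\times k$ Gram matrices of rank at most $d$. The singular orbits are those of rank at most $d-2$, and they have codimension $2(k-d)+3$.
\end{proof}

\begin{obs}
Theorem \ref{classical} applies whenever $\R^n/G^0$ has no boundary, that is, no stratum of codimension one. For simple groups, the representations whose orbit space has a boundary are listed by Gorodski, Kollross and Wilking \cite{GKW}. For groups outside the scope of Theorem \ref{classical}, Conjecture \ref{c1} is decided by Corollary \ref{crit}. We have not evaluated that criterion case by case.
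\end{obs}

\subsection{A symmetry that does not come from a group}

\begin{teo}\label{u3}
Let $U(3)$ act diagonally on $\C^3\oplus\C^3=\R^{12}$. It contains every orthogonal map that preserves each of its orbits. Its subgroup $SU(3)$ has the same orbits and acts freely on some of them. Nevertheless, for either boundary condition, every $U(3)$-invariant $C^2$ region has an eigenvalue that is not $U(3)$-simple.
\end{teo}

\begin{proof}
Write a point as $(x_1,x_2)$, with $x_a=(x_{a1},x_{a2},x_{a3})$. The invariant polynomials are generated by the products $H_{ab}=\sum_jx_{aj}\bar x_{bj}$. An orthogonal map that preserves $H_{11}$, $H_{22}$ and $\operatorname{Re}H_{12}$ acts by one element of $O(6)$ on both vectors. If it also preserves $\operatorname{Im}H_{12}$, that element is unitary. The assertions on $SU(3)$ hold because two vectors span at most a complex plane.

Put $\theta=x_{11}x_{22}-x_{12}x_{21}$. Consider the $\C^2$-valued harmonic polynomials $p$ and $p'$ with components
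\[
p_c=\theta\,x_{c1},\qquad p'_c=\bar\theta\,x_{c3}\qquad(c=1,2).
\]
We have $\nabla H_{ab}\cdot\nabla=2(x_a\cdot\partial_{x_b}+\bar x_b\cdot\partial_{\bar x_a})$. It follows that
\[
\nabla H_{ab}\cdot\nabla p_c=2(\delta_{ab}p_c+\delta_{bc}p_a),
\]
and the same formula holds for $p'$. So for each $A\in\cA$ there is a single matrix $\mathsf a$ of invariant polynomials with $Ap=\mathsf ap$ and $Ap'=\mathsf ap'$.

Let $g\in GL_2(\C)$ act on the index $a$. Then $p$ is multiplied by $(\det g)\,g$, and $p'$ by $(\overline{\det g})\,g$. Hence the matrices $\langle pp^*\rangle$ and $\langle p'p'^*\rangle$ transform in the same way. The orthonormal pairs form a single $U(3)$-orbit, which is stable under $U(2)$. On it both matrices are positive scalars, by Schur's lemma. After rescaling $p'$, they agree on all independent pairs, and so everywhere.

Therefore (\ref{R}) holds for the real and imaginary parts of the $p_c$, with sign $+1$, together with those of the $p'_c$, with sign $-1$. The centre of $U(3)$ acts with weight $3$ on $p$ and with weight $-1$ on $p'$. Let $X$ be the orthogonal projection on the real functions of weights $\pm3$. Then $\sum\epsilon_\alpha(Xu_\alpha,u_\alpha)=\|p\|^2>0$. By Lemma \ref{gns}, $X$ does not commute with $\cM$.

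But $X$ commutes with $U(3)$ and with the Laplacian. If all eigenvalues were $U(3)$-simple, $X$ would be $0$ or $1$ on each eigenspace, and it would commute with $\cM$.
\end{proof}

\section{Rapidly oscillating perturbations of a spherical boundary}\label{s5}

It remains to prove the following result, stated in the notation of the proof of Theorem \ref{main}.

\begin{teo}\label{boundary}
Let $\cZ=F^{-1}(0)$ be a submanifold of finite codimension on which $\lambda>0$ and (\ref{Y}) holds. Let $z_*\in\cZ$ be a smooth point whose region coincides, near a boundary orbit, with a ball centred at the origin. Then (\ref{R}) holds at $z_*$.
\end{teo}

\subsection{Formal operators}

After a dilation, the ball is the unit ball. Let $t$ be the distance in $S^{n-1}$ to the given orbit. Since $G$ is not transitive, there is an interval $I$ of small positive numbers such that $\Sigma=\{t\in I\}$ is nonempty and lies in the spherical piece. We may assume that $t$ is smooth on $\Sigma$ with $|\nabla t|=1$. Its level sets $\Sigma_\tau$ are compact invariant hypersurfaces of the sphere.

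Let $L\geq0$ be the Laplacian of the sphere and let $D=-i\partial_t$. Then
\[
L=D^2-i\beta D+L^\perp,
\]
where $\beta=-Lt$ and $L^\perp\geq0$ is the Laplacian of the level sets. Put
\[
\mu=(n-2)/2,\qquad w=L^\perp-\lambda .
\]

Let $\cF$ be the algebra of smooth complex invariant functions on $\Sigma$. We treat $\lambda$ as a variable and work over $\Bbbk=\C[\lambda,\lambda^{-1}]$. Let $\cD$ be the $\Bbbk$-algebra of differential operators on $\Sigma$ generated by $L$ and $\cF$. It is stable under transposition, $A\mapsto A^\top$. It contains $D$, by the spherical form of (\ref{grad}).

Let $\cC\subset\cD$ be the subalgebra of operators that commute with $t$. Taking commutators with $t$ shows that $\cD=\bigoplus_{j\geq0}\cC D^j$. We embed $\cD$ in the algebra $\cP$ of formal series $\sum_{j\leq j_0}c_jD^j$ with $c_j\in\cC$. The product is given by
\begin{equation}\label{leib}
D^jc=\sum_{l\geq0}\binom jl(\operatorname{ad}D)^l(c)\,D^{j-l}.
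\end{equation}
\emph{Order} always means order in $D$. A sequence in $\cP$ tends to zero if its orders tend to $-\infty$. We write $\res T$ for the coefficient of $D^{-1}$ in $T$.

Replacing $D$ by $\omega+D$ and expanding in powers of $\omega^{-1}$ defines a homomorphism
\[
\cP\longrightarrow\cD((\omega^{-1})),\qquad T\longmapsto T_\omega .
\]
For $T\in\cD$ we have $T_\omega=e^{-i\omega t}Te^{i\omega t}$. For $f\in\cF$ we also put $S_\omega(f)=e^{-i\omega t}S(fe^{i\omega t})$, that is,
\[
S_\omega(f)=f\quad\text{(Dirichlet)},\qquad S_\omega(f)=\omega fD+S(f)\quad\text{(Neumann)}.
\]
Let $S_0$ be the leading coefficient of $S_\omega(1)$. It equals $1$ in the Dirichlet case and $D$ in the Neumann case.

On the unit ball, the Dirichlet-to-Neumann operator of $\Delta+\lambda$ multiplies the spherical harmonics of degree $s-\mu$ by
\[
-\mu+\sqrt\lambda\,J_s'(\sqrt\lambda)/J_s(\sqrt\lambda).
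\]
By the power series of the Bessel function $J_s$, this has a complete expansion as $s\to\infty$, with coefficients polynomial in $\lambda$. Let $g(s)$ be this expansion in the Dirichlet case, and its reciprocal in the Neumann case. Respectively,
\[
g(s)=s-\mu-\tfrac\lambda2s^{-1}+\cdots,\qquad
g(s)=s^{-1}+\mu s^{-2}+\bigl(\mu^2+\tfrac\lambda2\bigr)s^{-3}+\cdots .
\]
Let $\nu\in\cP$ be the unique square root of $L+\mu^2$ with leading term $D$. The operator that governs the calculation is the odd part
\[
K=\tfrac12\bigl(g(\nu)-g(-\nu)\bigr)\in\cP .
\]

We need one of its coefficients. Put $\tilde D=D-i\beta/2$. Then
\[
\nu^2=\tilde D^2+W,\qquad W=L^\perp+\mu^2+\tfrac12\partial_t\beta+\tfrac14\beta^2 .
\]
Hence $\nu=\tilde D+\frac12W\tilde D^{-1}+\cdots$ and $\nu^{-1}=\tilde D^{-1}-\frac12W\tilde D^{-3}+\cdots$. Define
\begin{equation}\label{rho}
\begin{array}{ll}
\rho=\res K=\tfrac12(W-\lambda)&\text{(Dirichlet)},\\[4pt]
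\rho=\res\bigl(DK(D-i\beta)\bigr)=\tfrac12(\lambda-W)+\mu^2+\tfrac14\beta^2\quad&\text{(Neumann)}.
\end{array}
\end{equation}
For the second formula, write $D=\tilde D+i\beta/2$ and $D-i\beta=\tilde D-i\beta/2$. In both cases $\rho^\top=\rho$.

\begin{lema}\label{ideal}
The two-sided ideal of $\cD$ generated by $\rho$ is $\cD$. Moreover, $\cD D+\cD w=\cD$.
\end{lema}

\begin{proof}
Identify $\Sigma$ with $I\times\Sigma_{t_0}$ along normal geodesics, and put $\zeta=e^{i(t-t_0)}$. The metric of $\Sigma_t$ is obtained from that of $\Sigma_{t_0}$ by applying to tangent vectors the endomorphism
\[
C=\cos(t-t_0)+\sin(t-t_0)\,\mathsf A=\tfrac12(1-i\mathsf A)\zeta+\tfrac12(1+i\mathsf A)\zeta^{-1}.
\]
Here $\mathsf A$ is, up to sign, the shape operator of $\Sigma_{t_0}$. It is real and symmetric, so $1-i\mathsf A$ is invertible. Thus $\mathsf d=\det C$ is a Laurent polynomial in $\zeta$ with top term $\mathsf d_0\zeta^{2\mu}$, where $\mathsf d_0\in\cF$ vanishes nowhere. We have
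\[
\beta=\mathsf d^{-1}\partial_t\mathsf d,\qquad
L^\perp=-\mathsf d^{-1}\dv(\mathsf d\,C^{-2}\nabla\,\cdot\,),
\]
where $\dv$ and $\nabla$ are those of $\Sigma_{t_0}$.

These expressions are rational in $\zeta$. As $\zeta\to\infty$, we have $\beta\to2i\mu$ and $\partial_t\beta\to0$, and the coefficients of $L^\perp$ tend to $0$. Consequently $W\to0$, $\rho\to\mp\lambda/2$ and $w\to-\lambda$.

Let $T$ be $\rho$ or $w$. Then $\mathsf d^3T$ is a Laurent polynomial in $\zeta$ whose coefficients are differential operators on $\Sigma_{t_0}$. Its top term is a nonzero constant times $\lambda\mathsf d_0^3\zeta^{6\mu}$, which is invertible in $\cD$. Since $\operatorname{ad}D$ multiplies the term in $\zeta^l$ by $l$, a polynomial in $\operatorname{ad}D$ isolates the top term. Both ideals in the statement are stable under $\operatorname{ad}D$, so both contain an invertible element.
\end{proof}

\subsection{Differentiation of quadratic relations}

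Call $z\in\cZ$ \emph{round at} $\tau\in I$ if $z$ is smooth and its region coincides with the unit ball near $\Sigma_\tau$. Let $\phi_\alpha$ be the trace of $u_\alpha$. For $q=\sum_ja_j\otimes b_j\in\cD\otimes_\Bbbk\cD$, put
\[
q[z](\tau)=\sum_{\alpha,j}\epsilon_\alpha\int_{\Sigma_\tau}(a_j\phi_\alpha)(b_j\phi_\alpha),
\]
where $\lambda$ takes its value at $z$.

Let $\cQ$ be the set of all $q$ such that $q[z](\tau)=0$ for every $\tau\in I$ and every $z\in\cZ$ that is round at $\tau$. It is a $\Bbbk$-module, stable under exchange of the two factors. We say that a series in $\omega^{-1}$ belongs to $\cQ$ if all its coefficients do. Our aim is to show that $\cQ=\cD\otimes\cD$.

Taking $\sigma$ to be a function of $t$ in (\ref{had}) and (\ref{Y}) gives a first relation:
\begin{equation}\label{seed}
1\otimes1\in\cQ\quad\text{(Dirichlet)},\qquad
-D\otimes D+1\otimes w\in\cQ\quad\text{(Neumann)}.
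\end{equation}
Integration by parts gives the following rule:
\begin{equation}\label{parts}
\sum_ja_j\otimes c_jAb\in\cQ\ \text{ for all }A\in\cD
\quad\Longrightarrow\quad
\cD\Bigl(\sum_jc_j^\top a_j\Bigr)\otimes\cD b\subset\cQ .
\end{equation}
Indeed, let $B=\sum c_j^\top a_j$, and let $\chi(t)$ be a test function supported where $z$ is round. Then
\[
\int_\Sigma\chi\,(A'B\phi)(Ab\phi)=\sum_j\int_\Sigma(a_j\phi)\bigl(c_j(A'^\top\chi A)b\phi\bigr),
\]
and the signed sum of the right sides over the $\phi_\alpha$ vanishes by hypothesis.

\begin{lema}\label{rule}
If $\sum_ja_j\otimes b_j\in\cQ$ and $f\in\cF$, then
\[
\sum_j\Bigl(a_j\otimes(b_jK)_\omega S_\omega(f)+b_j\otimes(a_jK)_\omega S_\omega(f)\Bigr)\in\cQ .
\]
\end{lema}

\begin{proof}
Let $z=(h,\lambda,v)$ be round at $\tau_0$. It is then round on the closure of a small interval $I'$ around $\tau_0$. Put $\Sigma'=\{t\in I'\}$. By continuity, it is enough to prove that the coefficients of the series vanish at $(z,\tau)$ for all but finitely many $\tau\in I'$.

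\emph{The boundary operator.} Consider the solutions of $(\Delta+\lambda)u=0$ in $h(\Omega)$ that are orthogonal to the eigenspace. Let $\cG$ send their Dirichlet data to their Neumann data in the Dirichlet case, and conversely in the Neumann case. Extend $\cG$ by zero on the traces of eigenfunctions.

The operator $\cG$ is a classical pseudodifferential operator, and its full symbol near a point depends only on the boundary near that point (see \cite{LU}). So on $\Sigma'$ it agrees, modulo smoothing operators, with the corresponding operator of the unit ball.

For a classical operator $T$ and a test function $\psi$ on $\Sigma'$, the function $e^{-i\omega t}T(e^{i\omega t}\psi)$ has complete expansions in $C^\infty$ as $\omega\to\pm\infty$. Their coefficients are differential operators applied to $\psi$ \cite{Ho}. For $T=(L+\mu^2)^{1/2}$, the expansion has leading term $|\omega|$ and square $(L+\mu^2)_\omega$. By uniqueness of such a square root, it is $\pm\nu_\omega$. Consequently
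\begin{equation}\label{wkb}
e^{-i\omega t}\cG(e^{i\omega t}\psi)\sim g(\pm\nu)_\omega\psi\qquad(\omega\to\pm\infty).
\end{equation}

\emph{Admissible perturbations.} For an invariant test function $\sigma$ on $\Sigma'$, let $V_\sigma=\sigma(x/|x|)\chi(|x|)x$, where $\chi$ is a fixed cutoff near $1$. Put $\dot z_\sigma=(V_\sigma\circ h,0,0)$, and let $\dot u_\alpha$ be the derivative of $u_\alpha$ in this direction.

We impose two conditions on $\sigma$: that $dF(z)\dot z_\sigma=0$, and that each $\dot u_\alpha$ be orthogonal to the eigenspace. Together they say that $\sigma$ is annihilated by a finite dimensional space $\cL$ of invariant distributions on $\Sigma'$.

Let $T_\tau$ be the space of smooth directions whose first component vanishes near $h^{-1}(\Sigma_\tau)$. We discard $\tau\in I'$ in either of two cases:
\begin{itemize}
\item a nonzero linear combination of the components of $dF(z)$ vanishes on $T_\tau$;
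\item an element of $\cL$ has nonempty singular support contained in $\Sigma_\tau$.
\end{itemize}
In each case, the functionals obtained for different $\tau$ are linearly independent and lie in a fixed finite dimensional space. So only finitely many values are discarded. Fix one of the others.

Suppose that $\sigma$ is annihilated by $\cL$ and vanishes near $\Sigma_\tau$. The map $dF(z)$ is surjective on $T_\tau$. The implicit function theorem, applied in a finite dimensional subspace of $T_\tau$, gives a curve in $\cZ$ through $z$ with velocity $\dot z_\sigma$, all of whose points are round at $\tau$.

By elliptic regularity, the traces vary smoothly along this curve. We have $\dot\lambda=0$, so (\ref{shape}) gives $\dot\phi_\alpha=-\cG S(\sigma)\phi_\alpha$ near $\Sigma_\tau$. Differentiating the given relation along the curve yields $\Xi(\sigma)=0$, where
\[
\Xi(\sigma)=\sum_{\alpha,j}\epsilon_\alpha\int_{\Sigma_\tau}
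(a_j\phi_\alpha)\bigl(b_j\cG S(\sigma)\phi_\alpha\bigr)+(b_j\phi_\alpha)\bigl(a_j\cG S(\sigma)\phi_\alpha\bigr).
\]

\emph{Comparison of the two expansions.} This formula defines $\Xi$ as an invariant distribution on $\Sigma'$. It is smooth off $\Sigma_\tau$, because $\cG$ is pseudolocal. By what we have just shown, $\Xi=\ell+\Xi_0$, with $\ell\in\cL$ and $\Xi_0$ supported in $\Sigma_\tau$. The singular support of $\ell$ then lies in $\Sigma_\tau$, so $\ell$ is smooth by the choice of $\tau$.

Cut $f$ off so that it has compact support in $\Sigma'$, without changing it near $\Sigma_\tau$. Then $e^{-i\omega\tau}\Xi_0(fe^{i\omega t})$ is a polynomial in $\omega$, and $\ell(fe^{i\omega t})$ decays rapidly. Hence $e^{-i\omega\tau}\Xi(fe^{i\omega t})$ has the same expansion as $\omega\to+\infty$ and as $\omega\to-\infty$. By (\ref{wkb}), the difference of the two expansions is twice the series in the statement, evaluated at $(z,\tau)$.
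\end{proof}

\subsection{From symmetrized to ordered products}

Lemma \ref{rule} lets $K$ act on both factors of a relation. We now show how to make it act on one factor only.

A \emph{polynomial family} is a family in $\cP$, indexed by $k\in\Z^l$, of the form
\[
P(k)=\sum_{j\geq0}c_j(k)D^{e(k)-j}.
\]
Here the \emph{exponent} $e(k)$ is an affine integer function, and each $c_j$ is a polynomial in $k$ with coefficients in $\cC$. The coefficients of the power series $\omega^{-e(k)}P(k)_\omega$ are then polynomials in $k$. By (\ref{leib}), products of polynomial families are polynomial families. We need two examples.

First, if $Z\in\cP$ has leading term $D$, then $Z^k$, $k\in\Z$, is a polynomial family. Indeed, the identity $Z^{k+1}=ZZ^k$ expresses $c_j(k+1)-c_j(k)$ linearly through $c_0(k),\dots,c_{j-1}(k)$, and we can use induction on $j$.

Second, for $T=\sum_jt_jD^{-j}\in\cP$, put
\[
T^{[k]}=\sum_{j\geq1}(-1)^{j-1}\binom{k-1}{j-1}t_jD^{k-j}=(\res T)D^{k-1}+\cdots .
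\]
For $k\geq1$, this is an element of $\cD$, equal to $(-1)^{k-1}$ times the coefficient of $\omega^{-k}$ in $T_\omega$. For $k=0$, it is the part of $T$ of negative order.

Given tuples $a=(a_j)$ and $P=(P_j)$, we write $a\otimes P=\sum_ja_j\otimes P_j$. Right multiplication of tuples is componentwise.

\begin{lema}\label{chain}
Let $a$ be a tuple in $\cD$. Let $P(k)$, $k\in\Z$, be a tuple of polynomial families with exponent $k+\mathrm{const}$ and leading coefficients $c_0(k)$. Suppose that, for all large $k$, the entries of $P(k)$ lie in $\cD$ and $a\otimes P(k)\in\cQ$. Then
\[
a\otimes P(k)_\omega\,A\,S_\omega(1)\in\cQ\qquad\text{for all }k\in\Z\text{ and }A\in\cD .
\]
In particular, $a\otimes c_0(k)AS_0\in\cQ$.
\end{lema}

\begin{proof}
Let $\cN$ be the set of tuples $T$ in $\cP$ such that
\[
a\otimes(TK)_\omega S_\omega(f)\in\cQ\qquad\text{for all }f\in\cF .
\]
It is a $\Bbbk$-module. It is closed, since each coefficient involves only finitely many terms of $T$.

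We shall use the following interpolation principle. If a polynomial family lies in $\cN$ for a Zariski dense set of indices, then it lies in $\cN$ for all indices. This holds because a vector valued polynomial that lies in a subspace on a Zariski dense set lies in it everywhere.

\emph{Step 1: any family $P(k)$ as in the statement lies in $\cN$ for all $k$.} For large $k$, Lemma \ref{rule} gives
\[
a\otimes(P(k)K)_\omega S_\omega(f)+P(k)\otimes(aK)_\omega S_\omega(f)\in\cQ .
\]
The degree in $\omega$ of the second term is bounded independently of $k$. So, for fixed $j$ and all large $k$, the coefficient of $\omega^{k-j}$ in the first term lies in $\cQ$. This coefficient is a polynomial in $k$. It therefore lies in $\cQ$ for every $k$.

\emph{Step 2: if $T\in\cN$ has order at most $-2$, then $TZ_f\in\cN$, where $Z_f=KS(f)$.} We can write
\[
S_\omega(f)=\sum_b(X_b)_\omega Y_b,\qquad S(f)=\sum_bX_bY_b,
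\]
with $X_b,Y_b\in\cD$ and with $KX_b$ of order at most $1$. In the Dirichlet case take the single pair $(f,1)$. In the Neumann case take the pairs $(fD,D)$ and $(1,S(f)-fD^2)$.

Taking the coefficient of $\omega^{-k}$ in the definition of $\cN$ shows that
\[
a\otimes\sum_b(TKX_b)^{[k]}Y_b\in\cQ\qquad(k\geq1).
\]
Apply Step 1 to this family and put $k=0$. Since $TKX_b$ has negative order, we obtain $\sum_bTKX_bY_b=TZ_f\in\cN$.

\emph{Step 3: arbitrary words.} Each $Z_f$ has order at most $1$. Moreover, $Z_1$ is a Laurent series in $\nu^{-1}$ over $\Bbbk$ with leading term $\nu$. Consider the polynomial family
\[
P(k)\,Z_1^{k_0}Z_{f_1}Z_1^{k_1}\cdots Z_{f_l}Z_1^{k_l}.
\]
By Steps 1 and 2, it lies in $\cN$ when all $k_j\geq0$ and $k+\sum k_j$ is sufficiently negative. These indices are Zariski dense, so it lies in $\cN$ for all integers $k,k_0,\dots,k_l$. Hence $P(k)\cR\subset\cN$, where $\cR$ is the closed subalgebra of $\cP$ generated by $Z_1^{-1}$ and the $Z_f$.

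\emph{Step 4: $\cR$ contains $\cD$ and $K^{-1}$.} By the form of $Z_1$, the algebra $\cR$ contains every Laurent series in $\nu^{-1}$ over $\Bbbk$. So it contains $L$, $K^{-1}$ and all $S(f)=K^{-1}Z_f$. This settles the Dirichlet case.

In the Neumann case, put $M=L-\lambda$ and
\[
\Theta(T)=MT+TM=\bigl(2T+[M,T]M^{-1}\bigr)M .
\]
The map $T\mapsto[M,T]M^{-1}$ lowers the order. A geometric series therefore shows that $\Theta$ is invertible on $\cP$, and that $\Theta^{-1}$ preserves $\cR$ and lowers the order by two. A direct calculation gives $\Theta(f)=2S(f)+(Lf)$, where $(Lf)\in\cF$. Iterating this identity,
\[
f=2\sum_{j\geq0}\Theta^{-j-1}\bigl(S(L^jf)\bigr)\in\cR .
\]

\emph{Step 5: conclusion.} For $A\in\cD$ we now have $P(k)AK^{-1}\in\cN$. Thus $a\otimes P(k)_\omega A_\omega S_\omega(1)\in\cQ$. For $c\in\cC$, the operator
\[
cD^j=c\bigl((\omega+D)-\omega\bigr)^j
\]
is a combination of the $(cD^l)_\omega$ with coefficients in $\C[\omega]$. We may therefore replace $A_\omega$ by $A$. The last assertion of the lemma is the leading coefficient in $\omega$.
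\end{proof}

\subsection{Proof of Theorem \ref{boundary}}

\emph{Step 1: there is $B\in\cD$ with leading coefficient $\rho$ such that $\cD B\otimes\cD S_0\subset\cQ$.} Apply Lemma \ref{rule} to (\ref{seed}) with $f=1$.

In the Dirichlet case we obtain $1\otimes K_\omega\in\cQ$, so $1\otimes K^{[k]}\in\cQ$ for $k\geq1$. Lemma \ref{chain} gives $1\otimes\rho A\in\cQ$ for all $A\in\cD$. By (\ref{parts}), we can take $B=\rho$.

In the Neumann case, $w$ is symmetric on each level set, so $1\otimes wb-w\otimes b\in\cQ$ for all $b$. We obtain
\[
a\otimes T_\omega S_\omega(1)\in\cQ,\qquad a=(-D,w),\quad T=(DK,K).
\]
Since $S_\omega(1)=(D-i\beta)_\omega D+w$, Lemma \ref{chain} applies to the family
\[
P(k)=\bigl(T(D-i\beta)\bigr)^{[k]}D+T^{[k]}w .
\]
By (\ref{rho}), its leading coefficients are $(\rho,c)$, where $c=\res(K(D-i\beta))\in\cC$. Hence
\[
-D\otimes\rho AD+w\otimes cAD\in\cQ\qquad\text{for all }A\in\cD .
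\]
By (\ref{parts}), we can take $B=\rho D-c^\top w$.

\emph{Step 2: $\cD S_0\otimes\cD S_0\subset\cQ$.} Fix $A'\in\cD$. By Step 1, Lemma \ref{chain} applies to $a=A'S_0$ and $P(k)=D^kB$. It gives $A'S_0\otimes\rho AS_0\in\cQ$ for all $A\in\cD$. Exchanging the factors and using (\ref{parts}), we find
\[
\cD\rho AS_0\otimes\cD S_0\subset\cQ\qquad\text{for all }A\in\cD .
\]
The claim follows from Lemma \ref{ideal}.

\emph{Step 3: $\cQ=\cD\otimes\cD$.} In the Dirichlet case this is Step 2. In the Neumann case, suppose that $a\otimes\cD D\subset\cQ$ for some $a\in\cD$. Apply Lemma \ref{chain} to $P(k)=D^k$ and put $k=0$. We get
\[
a\otimes A(\omega D+L-\lambda)\in\cQ\qquad\text{for all }A\in\cD .
\]
Since $L-\lambda-w\in\cD D$, it follows that $a\otimes\cD w\subset\cQ$. By Lemma \ref{ideal}, $a\otimes\cD\subset\cQ$.

By Step 2, this argument applies to every $a\in\cD D$. After an exchange of factors, it applies to every $a\in\cD$.

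\emph{Step 4: passage to the interior.} The point $z_*$ is round at every $\tau\in I$. Since $fa\otimes b\in\cQ$ for all $f\in\cF$, its traces satisfy
\begin{equation}\label{last}
\sum_\alpha\epsilon_\alpha\langle a\phi_\alpha\cdot b\phi_\alpha\rangle=0\ \text{ on }\Sigma\qquad\text{for all }a,b\in\cD .
\end{equation}
Let $\varrho=|x|$. On the cone over $\Sigma$, each $A\in\cA$ is a finite sum of terms $\varrho^j\partial_\varrho^l\,b$ with $b\in\cD$. The eigenfunctions satisfy
\[
\partial_\varrho^2u=-(n-1)\varrho^{-1}\partial_\varrho u+\varrho^{-2}Lu-\lambda u .
\]
Together with the boundary condition, this shows that every radial derivative of $Au_\alpha$ on $\Sigma$ has the form $a\phi_\alpha$, with $a\in\cD$ independent of $\alpha$.

By (\ref{last}), for all $A,A'\in\cA$ the function $\sum\epsilon_\alpha\langle Au_\alpha\cdot A'u_\alpha\rangle$ vanishes to infinite order on $\Sigma$. Eigenfunctions extend analytically across an analytic piece of the boundary \cite{MN}. So this function is analytic in a connected open set that contains the region and $\Sigma$, and it vanishes identically. This is (\ref{R}). \qed

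\end{document}
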